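\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Mor}{Mor}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\ls}[1]{(\!(#1)\!)}

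\begin{document}
\title[Norms from Fano hypersurfaces]{Norms from Fano hypersurfaces over two-dimensional local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\bC\ls{x,y}$ has the property $C_1^1$ conjectured by Kato and Kuzumaki. More generally, suppose $K$ is the fraction field of a $2$-dimensional excellent Henselian local domain with algebraically closed residue field of characteristic $0$. We show that $K^\times$ is generated by norms from the closed points of any hypersurface of degree $d\le n$ in $\bP^n_K$. The main tool is a finite determinacy theorem for the existence of rational points on separably rationally connected varieties, which also holds in positive and mixed characteristic. An application to iterated Laurent series over $K$ is included.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in the arithmetic of fields is that hypersurfaces of small degree should have many points over a field of small dimension. Kato and Kuzumaki made this precise in \cite{KK}. For a scheme $X$ of finite type over a field $K$, let $N_q(X/K)$ be the subgroup of the Milnor $K$-group $K^M_q(K)$ generated by the norms from the residue fields of the closed points of $X$. The field $K$ is said to be $C_i^q$ if
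\[
N_q(X/L)=K_q^M(L)
\]
for every finite extension $L/K$ and every hypersurface $X\subset\bP^n_L$ of degree $d$ with $d^i\le n$. In characteristic $0$, their conjecture says that $K$ is $C_i^q$ exactly when its cohomological dimension is at most $i+q$. It fails for certain fields built by transfinite constructions \cite{Merkurjev,CTM}, and the problem is to decide it for the fields that occur in geometry and arithmetic.

Suppose that $K=\bC\ls{x,y}$ is the fraction field of $\bC\ps{x,y}$. This field has cohomological dimension $2$, and in many respects it behaves like a totally imaginary number field; see \cite{CTOP}. The conjecture predicts that it is $C_1^1$. Our main theorem confirms this. Its proof is completed in Section~\ref{sec.Norms}.

\begin{Theoremx}\label{thm.A}
Let $(R,\fm,k)$ be a $2$-dimensional excellent Henselian local domain with $k$ algebraically closed of characteristic $0$, and let $K=\Frac R$. Then $N_1(X/K)=K^\times$ whenever $X$ is either
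\begin{enumerate}
\item a smooth projective rationally connected variety over $K$, or
\item a hypersurface of degree $d\le n$ in $\bP^n_K$, with arbitrary singularities.
\end{enumerate}
Consequently $K$ is $C_1^1$.
\end{Theoremx}

Wittenberg proved that $p$-adic fields and totally imaginary number fields are $C_1^1$, and he also treated iterated Laurent series fields such as $\bC\ls{x}\ls{y}$ \cite{Wittenberg}. The work closest to ours is that of Izquierdo \cite{Izquierdo}, who proved the conjecture for $\bC(x_1,\dots,x_n)$ and $\bC(x_1,\dots,x_n)\ls{t}$ and obtained a partial result for $\bC\ls{x,y}$. There are further results for function fields of $p$-adic curves in \cite{ILA}, and transfer principles for Henselian valued fields in \cite{GK}. To our knowledge Theorem~\ref{thm.A} was open even for $R=\bC\ps{x,y}$.

Over a function field, Izquierdo's idea is to regard a given element $a$ as a constant. The field becomes the function field of a curve over $\bC(a)$, Tsen's theorem provides a point after a finite extension of $\bC(a)$, and $a$ is a norm from that extension. We follow the same plan with $\bC\ls{a}$ in place of $\bC(a)$. The curve is now replaced by a formal disc, to which Tsen's theorem does not apply. One can truncate the equations of $X$ and solve the truncated equations. However, the coordinates of the solution may lie in a very high power of $\fm$, and then Newton's method does not lead back to a point of $X$. In Section~\ref{sec.Deforming} we overcome this by deforming the solution along rational curves.

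\begin{Theoremx}\label{thm.B}
Let $A$ be a complete Noetherian local ring and $\delta$ an element of its maximal ideal. Let $\cS$ be a smooth projective scheme over $A\ps{\tau_1,\dots,\tau_r}[1/\delta]$ whose fibers are separably rationally connected of dimension $n$. Then there is an integer $c$ with the following property.

Suppose $A\to R$ is a local homomorphism to a $2$-dimensional complete Noetherian local domain $(R,\fm)$ in which $\delta\ne0$, and $t,t'\in\fm^{\oplus r}$ are congruent modulo $\delta^c$. Then the fiber $\cS_t$ has a point over $\Frac R$ if and only if $\cS_{t'}$ does.
\end{Theoremx}

The point of the statement is that $c$ depends neither on $R$ nor on the rational point. No assumption is made on the characteristic.

\begin{example}\label{ex.NotClosed}
Over a complete discrete valuation ring, Greenberg's theorem \cite{Greenberg} shows that in any projective family a limit of fibers with rational points has a rational point. This is false in dimension $2$, so the passage from the truncated equations to the original ones is not a formality.

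Let $R=k\ps{x,y}$ with $k$ of odd characteristic $p$. Put $y'=y+x^2$ and $Z'=Z+\tau W$, and define $X_\tau\subset\bP^5$ by
\begin{align*}
T_1^2&=xy\,ZW, & T_2^2&=(y^2-x^2)(Z^2-W^2),\\
T_3^2&=xy'Z'W, & T_4^2&=(y'^2-x^2)(Z'^2-W^2).
\end{align*}
If $q$ is a power of $p$ and $\tau=x^q$, take $Z=y^q$ and $W=x^q$. Then $Z'=y'^q$ and each right hand side is a $(q+1)$-st power, hence a square. So $X_{x^q}$ has a rational point for every $q$. On the other hand, a rational point of $X_0$ would have $(Z,W)\neq(0,0)$. If $ZW\ne0$ then $yy'$ would be a square, and if $ZW=0$ then $(y^2-x^2)(y'^2-x^2)$ would be a square. Both are impossible, as each is a product of pairwise non-associate primes of $R$.
\end{example}

In Section~\ref{sec.Laurent} we deduce from Theorem~\ref{thm.A} that $K\ls{t_1}\cdots\ls{t_m}$ is $C_1^{m+1}$ for every $m$, as the conjecture predicts.

We close the introduction by saying what is not proved here. We do not address the property $C_2^0$, nor local rings of dimension greater than $2$. In characteristic $p>0$ we obtain only that $N_1(X/K)$ has finite index in $K^\times$ when $R$ is complete and $X$ is separably rationally connected (Theorem~\ref{thm.Complete}). Theorem~\ref{thm.B} and Theorem~\ref{thm.Disc} hold in mixed characteristic, but our proof of Theorem~\ref{thm.A} does not extend there, because an element of $\fm$ can no longer be regarded as a constant.

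\section{Preliminaries}

\subsection{Rationally connected varieties}

We say that a smooth projective variety over a field is (separably) rationally connected if it is geometrically integral and has this property over an algebraic closure. The two notions agree in characteristic $0$. Separable rational connectedness is stable under products and is open in smooth projective families \cite[IV.3]{KollarBook}. In characteristic $0$, smooth hypersurfaces of degree $d\le n$ in $\bP^n$ are rationally connected \cite[V.2]{KollarBook}. We need three further results.

\begin{theorem}[{\cite{GHS,dJS}; see \cite[Th\'eor\`eme 7.5]{CT}}]\label{thm.GHS}
Let $k$ be algebraically closed, and let $F$ be either $k\ls{y}$ or an algebraic extension of $k(y)$. Every smooth projective separably rationally connected variety over $F$ has an $F$-point.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{KollarLocal}}]\label{thm.Kollar}
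Let $F$ be a field with a nontrivial Henselian valuation.\footnote{Koll\'ar's argument uses only that $F$ is large in the sense of \cite{Pop}, and these fields are large. See \cite{WittenbergSurvey} for an account in that generality.} Let $X$ be a smooth projective separably rationally connected $F$-variety and $x\in X(F)$. Then there is an $F$-morphism $f\colon\bP^1\to X$ with $f(0)=x$ and $f^*T_X$ ample.
\end{theorem}

\begin{theorem}[{\cite{HX}}]\label{thm.HX}
Let $F$ be a field of characteristic $0$, let $C$ be a smooth curve over $F$, and let $o\in C(F)$. Suppose $\mathcal X\to C$ is flat and projective with smooth rationally connected generic fiber. Then there is a morphism from a smooth projective rationally connected $F$-variety to $\mathcal X_o$.
\end{theorem}

We also use Popescu's theorem that a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones, and its consequence that excellent Henselian local rings have the Artin approximation property \cite{Popescu}.

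Finally, suppose $F'$ is a finite $K$-algebra and $X$ has a point over each residue field of $F'$. Then the norm of a unit of $F'$ lies in $N_1(X/K)$, since it is a product of powers of norms from those residue fields. In particular, $K^\times/N_1(X/K)$ is killed by the degree of any closed point of $X$.

\subsection{Bounded power series}\label{subsec.Bounded}

Let $\Lambda$ be a ring and $\delta\in\Lambda$ a nonzerodivisor. We call a series $f=\sum f_\nu Z^\nu\in\Lambda[1/\delta]\ps{Z}$ in finitely many variables \emph{$b$-bounded} if
\[
f_\nu\in\delta^{-b|\nu|}\Lambda\qquad\text{for all }\nu\ne0,
\]
and \emph{bounded} if it is $b$-bounded for some $b$. Bounded series form a ring. They are closed under substitution of bounded series without constant term, and under inversion when the constant term is a unit of $\Lambda[1/\delta]$.

The implicit function theorem also preserves boundedness. Indeed, let $f(Z,\eta)$ be a $b$-bounded system with $f(0,0)=0$ and $(\partial f/\partial\eta)(0,0)$ the identity. Then $\delta^{-2b}f(\delta^{3b}Z,\delta^{2b}\eta)$ has coefficients in $\Lambda$ and the same derivative in $\eta$ at the origin. Its solution has coefficients in $\Lambda$, so the solution of $f(Z,\eta(Z))=0$ is $3b$-bounded.

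If $\Lambda$ is $\delta$-adically complete, then $b$-bounded series can be evaluated at arguments in $\delta^{b+1}\Lambda$, compatibly with sums and products. At arguments in $\delta^{2b+1}\Lambda$, evaluation is also compatible with substituting $b$-bounded series without constant term into a $b$-bounded series. Both facts follow by rescaling the variables.

\section{Deforming rational points in arbitrary characteristic}\label{sec.Deforming}

In this section we prove Theorem~\ref{thm.B}, and we keep its notation. Put $P=A\ps{\tau}$ and $B=\Spec P[1/\delta]$, and fix an embedding $\cS\subset\bP^N_B$. We may assume $n\ge1$.

The proof glues two local deformations of the given point along the exceptional curve of a blowup of $\Spec R$. There is an obstruction to gluing, and we remove it by letting one of the two deformations have poles along rational curves in $\cS$. This is a version of the comb construction of Koll\'ar, Miyaoka and Mori \cite{KMM}. The way it is organized is modeled on gluing with sprays in Oka theory \cite{Gromov} and on formal patching \cite{HHK}.

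Let $Y$ be an affine $B$-scheme of finite type. A \emph{model} of $Y$ is a finitely generated $P$-subalgebra $\Lambda_Y\subset\cO(Y)$ with $\Lambda_Y[1/\delta]=\cO(Y)$. If $\Lambda$ is a $P$-algebra without $\delta$-torsion, a point of $Y(\Lambda[1/\delta])$ is \emph{integral} if it maps $\Lambda_Y$ into $\Lambda$. An \emph{expansion} of $Y$ is a ring homomorphism
\[
e\colon\cO(Y)\to\cO(Y)\ps{\sigma_1,\dots,\sigma_r,\xi_1,\dots,\xi_s}
\]
such that each $e(\phi)$ is bounded with respect to $\Lambda_Y$ and has constant term $\phi$, and such that $e(\phi)=\phi(\tau+\sigma)$ for $\phi\in P$. Our first lemma is a universal form of the lifting lemmas of Tougeron and Elkik \cite{Elkik}.

\begin{lemma}\label{lem.Expansion}
Let $Y$ be smooth and affine over $B$, with a given model.
\begin{enumerate}
\item If $\partial_1,\dots,\partial_s$ are vector fields on $Y$ over $B$, there is an expansion in which the coefficient of $\xi_j$ in $e(\phi)$ is $\partial_j\phi$ for all $\phi$.
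\item If $\psi\colon Y\to\bA^s_B$ is smooth, there is an expansion with $e(\psi)=\psi+\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z$ be a column of generators of the model. Let $F$ be a column of polynomials over $P$ defining $Y$ in these coordinates, and let $\nabla$ be the Jacobian matrix of $F$, viewed over $\cO(Y)$. By smoothness the kernel and image of $\nabla$ are direct summands. Hence there is a matrix $G$ with $\nabla G\nabla=\nabla$ and $G\nabla G=G$. Consider the system
\[
(1-G\nabla)\eta+G\,F(\tau+\sigma,z+\eta)=\sum_j\xi_j\,\partial_jz .
\]
Its derivative in $\eta$ at the origin is the identity. So it has a bounded solution $\eta(\sigma,\xi)$, in which the coefficient of $\xi_j$ is $\partial_jz$. Put $\widetilde F=F(\tau+\sigma,z+\eta(\sigma,\xi))$. Multiplying the system by $G\nabla$ and using $\nabla\partial_jz=0$, we get $G\widetilde F=0$.

Suppose $\widetilde F$ vanishes in degrees less than $j$, where $j\ge1$. By the infinitesimal lifting property of $Y$, its part $\widetilde F_j$ of degree $j$ lies in the image of $\nabla$. Thus $\widetilde F_j=\nabla G\widetilde F_j=0$. By induction $\widetilde F=0$, and $z\mapsto z+\eta$ is the required expansion.

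(2) Since $Y$ is affine and $\psi$ is smooth, there are vector fields for which $(\partial_j\psi_i)$ is the identity matrix. Apply (1), solve $e(\psi)=\psi+\zeta$ for $\xi$ as a bounded series in $(\sigma,\zeta)$, and substitute.
\end{proof}

Next we choose the rational curves. Let $\mu$ be the coordinate on $\bP^1$, and let $H\subset\Mor_B(\bP^1,\cS)$ be the open subscheme of morphisms $f$ with $H^1(\bP^1,f^*T_{\cS/B}(-2))=0$. By deformation theory, the map from $H$ to the relative tangent bundle given by $f\mapsto(f(0),f'(0))$ is smooth \cite[II.1, II.3]{KollarBook}. A \emph{chart} is a triple $(U,\chi,M)$ in which
\begin{itemize}
\item $U=\cS\cap D_+(g)$ for a form $g$ of positive degree,
\item $\chi\colon U\to\bA^n_B$ is \'etale, and
\item $M\subset H$ is an affine open on which $f(0)\in U$.
\end{itemize}

\begin{lemma}\label{lem.Uniform}
There are finitely many charts $(U_i,\chi_i,M_i)$, and models of the $M_i$, with the following property. Let $O$ be a $P$-algebra which is a Henselian discrete valuation ring and in which $\delta$ is a nonzero nonunit. Then for every $s\in\cS(\Frac O)$ there are an index $i$ and an integral point $f\in M_i(\Frac O)$ with $f(0)=s$ and $f'(0)=0$.
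\end{lemma}

\begin{proof}
The scheme $H$ is a countable union of $B$-schemes of finite type, so it is covered by charts $M_1,M_2,\dots$. Fix coordinates on each. Multiplying the coordinates by a power of $\delta$ gives generators of a model. So if the lemma is false, then for each $j$ there is a pair $(O_j,s_j)$ for which no $M_i$ with $i\le j$ has a point with coordinates in $\delta^{-j}O_j$ lying over $(s_j,0)$.

Let $O^*$ be a nonprincipal ultraproduct of the $O_j$. It is a Henselian valuation ring, and so is its localization $O'=O^*[1/\delta]$. The residue field $F$ of $O'$ is the fraction field of the Henselian valuation ring $O^*/\bigcap_j\delta^jO^*$, which is not a field. The $s_j$ define a point $s\in\cS(\Frac O^*)$. Since $\Spec O'$ maps to $B$ and $\cS$ is proper over $B$, we have $s\in\cS(O')$.

Apply Theorem~\ref{thm.Kollar} to the reduction $\bar s\in\cS(F)$, and precompose the resulting curve with $\mu\mapsto\mu^2$. This gives an $F$-point of $H$ over $(\bar s,0)$, which lies in some $M_i$. By smoothness and Hensel's lemma it lifts to a point of $M_i(O')$ over $(s,0)$. The coordinates of the lift lie in $\delta^{-b}O^*$ for some $b$. By {\L}o\'s's theorem, for infinitely many $j$ there is a point of $M_i$ over $(s_j,0)$ with coordinates in $\delta^{-b}O_j$. This is a contradiction once $j\ge\max(i,b)$.
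\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
We first define $c$, using only the family $\cS$.

\subsection*{The constant}
Let
\[
J=\Bigl\{(v,v^*)\in\bA_B^{N+1}\times_B\bA_B^{N+1}\ :\ \sum v_jv_j^*=1,\ [v]\in\cS\Bigr\},
\]
with the model generated by $v$ and $v^*$. It is affine and smooth over $\cS$. Apply Lemma~\ref{lem.Expansion}(1) to a generating set of its vector fields to get an expansion $e_J$ in variables $(\sigma,\xi)$.

Now let $(U,\chi,M)$ be one of the charts from Lemma~\ref{lem.Uniform}. The map $M\to\bA^{2n}_B$ given by $\chi(f(0))$ and $(\chi\circ f)'(0)$ is smooth. Apply Lemma~\ref{lem.Expansion}(2) to it and set the first $n$ of the variables $\xi$ equal to zero. We get an expansion $e_M$ in variables $(\sigma,\eta_1,\dots,\eta_n)$ with
\begin{equation}\label{eq.eM}
e_M\bigl(\chi(f(0))\bigr)=\chi(f(0)),\qquad
e_M\bigl((\chi\circ f)'(0)\bigr)=(\chi\circ f)'(0)+\eta .
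\end{equation}
Choose a model of $U$ which maps into the model of $M$. Lemma~\ref{lem.Expansion}(2) gives an expansion $\gamma$ of $U$, in variables $(\sigma,\zeta)$, with $\gamma(\chi)=\chi+\zeta$.

Let $Y=J\times_\cS M$, an affine scheme, with the model generated by those of $J$ and $M$. We define two homomorphisms
\[
\alpha\colon\cO(U)\to\cO(Y)\ps{\sigma,\xi},\qquad
\beta\colon\cO(U)\to\cO(Y)\ps{\sigma,\eta,\mu}.
\]
A function on $U$ pulls back to an element of $\cO(J)[1/g(v)]$, and $\alpha$ is obtained by applying $e_J$. To define $\beta$, note that the preimage of $U$ under the universal morphism $M\times\bA^1\to\cS$ contains $M\times\{0\}$. So it contains the nonvanishing locus of some $q\in1+\mu\,\cO(M)[\mu]$. A function on $U$ pulls back to an element of $\cO(M)[\mu][1/q]$, and $\beta$ is obtained by applying $e_M$ and expanding in $\mu$. The values of $\alpha$ and $\beta$ are bounded by \S\ref{subsec.Bounded}.

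Put $\Phi=\alpha(\chi)-\chi$ and $\Psi=\beta(\chi)-\chi$. Since $\chi$ is \'etale,
\begin{equation}\label{eq.Etale}
\alpha=\gamma|_{\zeta=\Phi},\qquad\beta=\gamma|_{\zeta=\Psi}.
\end{equation}
By construction and by \eqref{eq.eM},
\begin{equation}\label{eq.Leading}
\Phi\equiv D\xi\pmod{(\sigma)+(\xi)^2},\qquad
\Psi\equiv\mu\bigl((\chi\circ f)'(0)+\eta\bigr)\pmod{\mu^2}
\end{equation}
for a matrix $D$ over $\cO(Y)$. As $J\to\cS$ is smooth and $Y$ is affine, $D$ has a right inverse $D^+$.

Choose $b\ge1$ so that, for each of the finitely many charts, $\delta^bD^+$ has entries in the model of $Y$ and the following series are $b$-bounded: $\Phi$, $\Psi$, $e_J(g(v))/g(v)$, $e_M(q)$, and the values of $e_J,e_M,\alpha,\beta,\gamma$ on generators of the models. Set
\[
a=2b+1,\qquad c=4a .
\]

\subsection*{A cover of the exceptional curve}
Let $R,t,t'$ be as in the theorem and $K=\Frac R$. By symmetry it suffices to start from a point $s\in\cS_t(K)$ and produce a point of $\cS_{t'}(K)$. We regard $R$ as a $P$-algebra by $\tau\mapsto t$.

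By \cite{Lipman} there is a projective birational morphism $\mathcal Z\to\Spec R$ such that $\mathcal Z$ is regular, $\fm\cO_{\mathcal Z}$ is invertible, and $s$ extends to a morphism $\mathcal Z\to\bP^N_R$. The closed fiber $E$ is a projective curve over $R/\fm$. Let $\mathfrak Z$ be the formal completion of $\mathcal Z$ along $E$, and write $\Lambda(W)=\Gamma(W,\cO_{\mathfrak Z})$ for an affine open $W\subset E$. This ring is regular and $\fm$-adically complete, hence $\delta$-adically complete, and it has no $\delta$-torsion.

Let $w$ be a generic point of $E$. The stalk $\cO_{\mathfrak Z,w}=\varinjlim\Lambda(W)$ is a Noetherian local ring with the same completion as $\cO_{\mathcal Z,w}$, so it is a discrete valuation ring. It is Henselian, being a filtered colimit of rings which are Henselian along $\fm$. Lemma~\ref{lem.Uniform} gives a chart and an integral point $f_w$ with $f_w(0)=s$ and $f_w'(0)=0$. This point is defined and integral over $\Lambda(W_w)$ for some affine open $W_w\ni w$. Shrink $W_w$ so that it meets no other irreducible component of the divisor of $\delta$ on $\mathcal Z$. Let $W_2$ be the disjoint union of the $W_w$.

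The line bundle $s^*\cO(1)$ is trivial on a dense open subset of $E$ containing the finite set $E\smallsetminus W_2$. Hence we may choose $h\in\Lambda(W_2)$ whose zero set $T\subset W_2$ is finite and meets every $W_w$, and such that $s^*\cO(1)$ is trivial on $W_1=E\smallsetminus T$. The curve $W_1$ has no complete component, so it is affine. Put
\[
W_0=W_1\cap W_2=W_2\smallsetminus T,\qquad\Lambda_j=\Lambda(W_j).
\]
Then $E=W_1\cup W_2$ and $h$ is a unit of $\Lambda_0$. Moreover $\delta\Lambda_0$ contains a power of $\fm\Lambda_0$.

The trivialization of $s^*\cO(1)$ lifts to $\Lambda_1$, so $s$ lifts to an integral point $(v,v^*)$ of $J$ over $\Lambda_1$. Together with $f_w$, it gives an integral point of the corresponding $Y$ over $\Lambda(W_0\cap W_w)$. From now on we specialize all our series at these points, using on each factor of $\Lambda_0$ and $\Lambda_2$ the chart attached to it. They remain $b$-bounded.

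\begin{claim}\label{clm.Linear}
There are $\rho\in\Lambda_1$, a matrix $\Xi$ over $\Lambda_1$, and an integer $l\ge1$ such that
\[
D\Xi\equiv\delta^b\rho\,I_n\pmod{\delta^{b+1}\Lambda_0}
\qquad\text{and}\qquad
\rho\Lambda_1+h^{-l}\Lambda_2=\Lambda_0 .
\]
\end{claim}

\begin{proof}[Proof of claim]
Choose $m$ with $\fm^m\Lambda_0\subset\delta^{2b+1}\Lambda_0$. The matrix $\delta^bD^+$ has entries in $\Lambda_0$. Modulo $\fm^m$, these are functions on the dense open subset $W_0$ of the affine curve $\Spec\Lambda_1/\fm^m\Lambda_1$. Let $\rho$ be a high power of an element of $\Lambda_1$ which vanishes on $W_1\smallsetminus W_0$ but at no generic point of $W_1$. Then $\rho\,\delta^bD^+$ is congruent modulo $\fm^m\Lambda_0$ to a matrix $\Xi$ over $\Lambda_1$. Since $D$ has entries in $\delta^{-b}\Lambda_0$, the first assertion follows.

The vector spaces
\[
\cO_E(W_0)/\bigl(\cO_E(W_1)+\cO_E(W_2)\bigr)=H^1(E,\cO_E)
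\qquad\text{and}\qquad\cO_E(W_1)/(\rho)
\]
have finite dimension over $R/\fm$. So $\rho\,\cO_E(W_1)+\cO_E(W_2)$ has finite codimension in $\cO_E(W_0)$. The latter is the increasing union of the subspaces $h^{-l}\cO_E(W_2)$. Thus for large $l$ the second assertion holds modulo $\fm$, and it follows by completeness.
\end{proof}

The exponent $l$ depends on $s$, and it may be very large. This does no harm, because $h$ is a unit of $\Lambda_0$.

\subsection*{Solving the gluing equation}
For $\theta_1\in\Lambda_1^n$ and $\theta_2\in\Lambda_2^n$, make the substitution
\begin{equation}\label{eq.Substitution}
\sigma=t'-t,\qquad\xi=\delta^{3a-b}\,\Xi\theta_1,\qquad
\eta=\delta^{a}\theta_2,\qquad\mu=\delta^{2a}h^{-l}.
\end{equation}
All of these arguments lie in $\delta^{2b+1}\Lambda_0$. The terms of $\Phi$ involving $\sigma$ become divisible by $\delta^{4a-b}$, and those of degree at least $2$ in $\xi$ by $\delta^{6a-4b}$. The terms of $\Psi$ divisible by $\mu^2$ become divisible by $\delta^{4a-2b}$. Each of these exponents is at least $3a+1$. By \eqref{eq.Leading}, Claim~\ref{clm.Linear}, and $f_w'(0)=0$, we obtain
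\[
\Theta(\theta_1,\theta_2):=\delta^{-3a}(\Phi-\Psi)
=\rho\theta_1-h^{-l}\theta_2+\delta\,Q(\theta_1,\theta_2),
\]
where $Q$ is given by power series whose coefficients lie in $\Lambda_0$ and tend to $0$ in the $\delta$-adic topology.

We solve $\Theta=0$ by successive approximation, starting from $\theta=(0,0)$. Suppose $\Theta(\theta)=\delta^ju$ with $j\ge1$ and $u\in\Lambda_0^n$. By Claim~\ref{clm.Linear} there is $\epsilon=(\epsilon_1,\epsilon_2)\in\Lambda_1^n\times\Lambda_2^n$ with $\rho\epsilon_1-h^{-l}\epsilon_2=-u$. Then $\Theta(\theta+\delta^j\epsilon)\in\delta^{j+1}\Lambda_0^n$. The resulting sequence converges, and at its limit $\Phi=\Psi$. Fix these values in \eqref{eq.Substitution}.

\subsection*{The new point}
The arguments $\sigma$ and $\xi$ are defined over $\Lambda_1$. Evaluating $e_J$ at them gives a point of $J$ over $t'$, and hence a point
\[
s_1\in\cS_{t'}(\Lambda_1[1/\delta]).
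\]
The arguments $\sigma$ and $\eta$ are defined over $\Lambda_2$. Evaluating $e_M$ at them gives a morphism $\tilde f\colon\bP^1\to\cS_{t'}$ over $\Lambda_2[1/\delta]$. Although $\mu$ has poles along $T$, it defines the point $[\delta^{2a}:h^l]$ of $\bP^1(\Lambda_2[1/\delta])$. So we may set
\[
s_2=\tilde f\bigl([\delta^{2a}:h^l]\bigr)\in\cS_{t'}(\Lambda_2[1/\delta]).
\]
The series $e_J(g(v))/g(v)$ and $e_M(q)$ evaluate to elements of $1+\delta\Lambda_0$, which are units. Hence over each factor of $\Lambda_0[1/\delta]$ the points $s_1$ and $s_2$ lie in $U$, and they are the evaluations of $\alpha$ and $\beta$ respectively. Since $\Phi=\Psi$, they agree by \eqref{eq.Etale}.

For $j=1,2$, let $\mathcal L_j\subset\Lambda_j^{N+1}$ be the submodule of vectors which lie on the line $s_j$ after inverting $\delta$. It is the kernel of a linear map, so its formation commutes with the flat base change $\Lambda_j\to\Lambda_0$. Thus $\mathcal L_1$ and $\mathcal L_2$ glue to a coherent subsheaf of $\cO_{\mathfrak Z}^{N+1}$. By Grothendieck's existence theorem \cite[5.1.4]{EGA}, it is the completion of a coherent subsheaf of $\cO_{\mathcal Z}^{N+1}$. The generic fiber of that sheaf is a line in $K^{N+1}$, which becomes $s_2$ over the extension $\Frac\Lambda(W_w)$ of $K$. It is therefore a point of $\cS_{t'}(K)$.
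\end{proof}

\section{Norms from rationally connected varieties}\label{sec.Norms}

We now prove Theorem~\ref{thm.A}. The argument has three parts:
\begin{itemize}
\item over a formal disc, points exist after an extension of the constants (Theorem~\ref{thm.Disc});
\item elements prime to the locus of bad reduction are norms (Proposition~\ref{prop.Good});
\item the primes of bad reduction can be removed (Proposition~\ref{prop.Bad}).
\end{itemize}
Only the last part needs residue characteristic $0$.

\begin{theorem}\label{thm.Disc}
Let $V$ be a complete discrete valuation ring with uniformizer $\pi$, and let $A=V\ps{y}$. Suppose $X$ is smooth and projective over $A_{(\pi)}$ with separably rationally connected fibers. Then there is a finite extension of discrete valuation rings $V\subset V'$ such that $X$ has a point over $\Frac V'\ps{y}$.
\end{theorem}

\begin{proof}
Extend $X$ to a family with the same properties over $A[1/\delta]$, for some $\delta\notin(\pi)$. By Weierstrass preparation we may assume $\delta$ is a distinguished polynomial of positive degree. Let $A^h$ be the Henselization of $V[y]_{(\pi,y)}$. It is excellent with completion $A$. By Popescu's theorem there are a smooth $A^h$-algebra $C$, an $A^h$-algebra map $\varphi\colon C\to A$, and a smooth projective scheme $\mathcal X$ over $C[1/\delta]$ with separably rationally connected fibers, such that $X=\varphi^*\mathcal X$.

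The completion of $C\otimes_{A^h}A$ along the section defined by $\varphi$ is a power series ring $A\ps{\tau_1,\dots,\tau_r}$. Let $\cS$ be the pullback of $\mathcal X$ to $A\ps{\tau}[1/\delta]$, so that $\cS_0=X$. Let $c$ be given by Theorem~\ref{thm.B}.

We have $A/\delta^c=V[y]/\delta^c=A^h/\delta^c$. As $C$ is smooth and $A^h$ is Henselian, the reduction of $\varphi$ modulo $\delta^c$ lifts to a map $\varphi'\colon C\to A^h$. It corresponds to a point $t\in(\delta^cA)^{\oplus r}$, and $\cS_t$ is the base change of $\varphi'^*\mathcal X$. Put $L=\Frac V$. The field $\Frac A^h$ is algebraic over $L(y)$. By Theorem~\ref{thm.GHS}, $\varphi'^*\mathcal X$ has a point over the compositum of $\Frac A^h$ with $\overline L$, and hence over its compositum with a finite extension $L'$ of $L$.

Let $V'$ be the valuation ring of $L'$. Then $\cS_t$ has a point over $\Frac V'\ps{y}$. Since $c$ does not depend on $V'$, Theorem~\ref{thm.B} applies with $R=V'\ps{y}$ and shows that $\cS_0$ has such a point as well.
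\end{proof}

For the next two propositions, $(R,\fm,k)$ is a $2$-dimensional complete normal local domain containing its algebraically closed residue field, $K=\Frac R$, and $X$ is a smooth projective separably rationally connected $K$-variety. Choose $0\ne\Delta\in\fm$ such that $X$ extends to a smooth projective family with separably rationally connected fibers over $R[1/\Delta]$. Let $\Sigma$ be the finite set of height $1$ primes containing $\Delta$.

\begin{proposition}[Good elements]\label{prop.Good}
If $a\in\fm$ lies in no prime of $\Sigma$, then $a\in N_1(X/K)$.
\end{proposition}

\begin{proof}
Since $R$ is complete, it contains $k\ps{a}$. We first eliminate the ramification of $R$ over this subring. By Abhyankar's lemma in characteristic $0$, and by Epp's theorem \cite{Epp} in general, there is a finite extension $k\ls{x}$ of $k\ls{a}$ with the following property.\footnote{Epp's theorem applies to each of the finitely many extensions $k\ps{a}\subset R_\fp$ with $\fp\ni a$ of height $1$, because the residue field of $R_\fp$ is a Laurent series field whose largest perfect subfield is $k$. As $k$ is perfect, its conclusion persists under further finite extension, so one field serves for all $\fp$.} If $K_1,\dots,K_e$ are the residue fields of $K\otimes_{k\ls{a}}k\ls{x}$ and $R_j$ is the normalization of $R$ in $K_j$, then the divisor of $x$ on each $R_j$ is reduced.

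Fix $j$. The residue field $\kappa(\fq)$ of a minimal prime $\fq$ of $xR_j$ is a Laurent series field over $k$. The elements of the maximal ideal of $R_j$ with zero derivative in $\kappa(\fq)$ form a proper $k$-subspace. As $k$ is infinite, we may choose $y$ in the maximal ideal outside all of these subspaces. Then $x,y$ is a system of parameters of $R_j$, and each $\kappa(\fq)$ is separable over $k\ls{y}$. It follows that $R_j$ is finite and flat over $A=k\ps{x,y}$, and \'etale over $A_{(x)}$.

By the hypothesis on $a$, the element $\Delta$ is a unit of $R_j\otimes_AA_{(x)}$. So we may pull back our family to this ring and take its Weil restriction to $A_{(x)}$. The result is smooth and projective, and its geometric fibers are products of separably rationally connected varieties. By Theorem~\ref{thm.Disc} it has a point over $\Frac A\otimes_{k\ls{x}}L$ for some finite extension $L$ of $k\ls{x}$. In other words, $X$ has a point over $K_j\otimes_{k\ls{x}}L$.

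Enlarge $L$ so that this holds for every $j$. Then $X$ has a point over every residue field of $K\otimes_{k\ls{a}}L$. The field $k\ls{a}$ is $C_1$ \cite{Lang}, so $a$ is the norm of an element $u\in L^\times$. Thus $a$ is also the norm of $1\otimes u$ from $K\otimes_{k\ls{a}}L$ to $K$.
\end{proof}

\begin{proposition}[Bad primes]\label{prop.Bad}
Suppose $k$ has characteristic $0$ and let $\fp\in\Sigma$. Then some element of $N_1(X/K)$ has valuation $1$ at $\fp$ and valuation $0$ at the other primes of $\Sigma$.
\end{proposition}

\begin{proof}
Let $\pi\in K$ be a uniformizer at $\fp$. The completion of $K$ at $\fp$ is $\kappa\ls{\pi}$, where $\kappa\cong k\ls{y}$. The field
\[
\Omega=\bigcup_{e\ge1}\kappa\ls{\pi^{1/e}}
\]
has a Henselian valuation with residue field $k$ and value group $\bQ\times\bZ$, ordered lexicographically. This ordered group is elementarily equivalent to $\bZ$. By the Ax--Kochen--Ershov theorem \cite{AxKochen}, the fields $\Omega$ and $k\ls{y}$ are elementarily equivalent.

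Write $X$ as a fiber of a smooth projective family $\mathcal X\to T$ of rationally connected varieties, with $T$ affine of finite type over $\bQ$. By Theorem~\ref{thm.GHS}, the map $\mathcal X\to T$ is surjective on $k\ls{y}$-points. This is a first-order statement, so the map is surjective on $\Omega$-points. Hence $X$ has a point over some $\kappa\ls{\pi^{1/e}}$.

That field is the completion of $K(\pi^{1/e})$ at its prime over $\fp$. Since $X$ is smooth, it also has a point over the Henselization there. So there is a finite extension $L/K$ with $X(L)\ne\emptyset$ which has a valuation $w$ over $\fp$ of residue degree $1$. By weak approximation, choose $u\in L^\times$ with valuation $1$ at $w$ and valuation $0$ at all other valuations over $\Sigma$. Then $N_{L/K}(u)$ is the required element.
\end{proof}

\begin{theorem}[Complete case]\label{thm.Complete}
Let $R$ be a $2$-dimensional complete Noetherian local domain which contains a field and has algebraically closed residue field. Let $X$ be a smooth projective separably rationally connected variety over $K=\Frac R$. Then $K^\times/N_1(X/K)$ is finite. It is trivial if $K$ has characteristic $0$.
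\end{theorem}

\begin{proof}
We may replace $R$ by its normalization. An element of $K^\times$ with valuation $0$ at every prime of $\Sigma$ is a unit in the semilocalization of $R$ at $\Sigma$. It is therefore a quotient $a/a'$ of elements of $R$ lying in no prime of $\Sigma$. Multiplying both by an element of $\fm$ which avoids these primes, we may assume $a,a'\in\fm$. By Proposition~\ref{prop.Good}, $N_1(X/K)$ contains the kernel of the valuation map $K^\times\to\bZ^\Sigma$.

Thus $K^\times/N_1(X/K)$ is finitely generated. It is also torsion, and hence finite. In characteristic $0$, Proposition~\ref{prop.Bad} shows that $N_1(X/K)$ surjects onto $\bZ^\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
The normalization of $R$ in a finite extension of $K$ again satisfies the hypotheses. So it suffices to prove (1) and (2), and we may assume $R$ is normal. Then $\widehat R$ is a normal domain; let $\widehat K$ be its fraction field.

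(1) Fix an embedding $X\subset\bP^N_K$ and let $a\in K^\times$. For each $e\ge1$ there is an affine $K$-scheme $Y_e$ of finite type parametrizing the following data:
\begin{itemize}
\item a commutative algebra structure on the free module of rank $e$;
\item elements $v_j,v_j^*$ of this algebra with $\sum v_jv_j^*=1$, such that $(v_0,\dots,v_N)$ satisfies the equations of $X$;
\item an element of this algebra with norm $a$.
\end{itemize}
By Theorem~\ref{thm.Complete}, some $Y_e$ has a $\widehat K$-point. Write its coordinates over a common denominator and apply Artin approximation to the homogenized equations, to high enough order that the denominator stays nonzero. This gives a $K$-point of $Y_e$, and so $a\in N_1(X/K)$.

(2) The hypersurface $X$ is a member of a pencil over $K$ whose generic member is smooth, and hence rationally connected. By Theorem~\ref{thm.HX}, there is a morphism $X'\to X$ with $X'$ smooth, projective and rationally connected over $K$. Then $K^\times=N_1(X'/K)\subset N_1(X/K)$.
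\end{proof}

\section{Iterated Laurent series}\label{sec.Laurent}

We finish with an application of Theorem~\ref{thm.A} to fields of higher cohomological dimension. The passage from a field to its field of Laurent series follows the method of \cite{Wittenberg,Izquierdo}. We use standard facts about residues and norms in Milnor $K$-theory, for which see \cite[Chapter 7]{GS}.

\begin{theorem}\label{thm.Laurent}
Let $K$ be as in Theorem~\ref{thm.A}, and put $K_m=K\ls{t_1}\cdots\ls{t_m}$. If $X$ is a smooth projective rationally connected variety over a finite extension $F$ of $K_m$, then $N_{m+1}(X/F)=K^M_{m+1}(F)$. In particular, $K_m$ is $C_1^{m+1}$.
\end{theorem}

\begin{proof}
The last assertion follows from the first by Theorem~\ref{thm.HX}, as above. We prove the first by induction on $m$, the case $m=0$ being Theorem~\ref{thm.A}. For $m\ge1$, write $F=L\ls{t}$ with $L$ finite over $K_{m-1}$. Let $\mathcal X$ be a regular flat projective model of $X$ over $L\ps{t}$.

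\begin{claim}\label{clm.Residue}
The residue map $\partial\colon N_{m+1}(X/F)\to K_m^M(L)$ is surjective.
\end{claim}

\begin{proof}[Proof of claim]
By Popescu's theorem, $\mathcal X$ is pulled back from a flat projective scheme over a smooth $L[t]$-algebra, whose fibers are smooth and rationally connected where $t\ne0$. The closed point of $\Spec L\ps{t}$ maps to an $L$-point of the base. Restrict the family to a smooth curve through this point which is not contained in $t=0$. Theorem~\ref{thm.HX} and the induction hypothesis then show that $N_m(\mathcal X_0/L)=K_m^M(L)$, where $\mathcal X_0$ is the special fiber.

Let $z$ be a closed point of $\mathcal X_0$. As $\mathcal X$ is regular, $z$ lies on a regular curve which is finite and flat over $L\ps{t}$. The generic point of this curve is a closed point of $X$ whose field $F_z$ is complete with residue field $L(z)$. The residue map $K^M_{m+1}(F_z)\to K_m^M(L(z))$ is surjective, and residues commute with norms. Hence the image of $\partial$ contains $N_m(\mathcal X_0/L)$.
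\end{proof}

It remains to show that the kernel of the residue map on $K^M_{m+1}(F)$ consists of norms. This kernel is generated by symbols of units. Since $1+tL\ps{t}$ is divisible, the kernel is the sum of the image of $K^M_{m+1}(L)$ and a divisible group.

By Theorem~\ref{thm.GHS}, $X$ has a point over $\overline L\ls{t}$. As $X$ is smooth, it has a point over the dense Henselian subfield $\overline L\otimes_LF$, and hence over $L'\ls{t}$ for some finite extension $L'/L$. A divisible group consists of norms from $L'\ls{t}$.

Finally, $K$ has cohomological dimension $2$ \cite[XIX, \S6]{SGA4}, so $L$ has cohomological dimension at most $m+1$. Corestriction from $L'$ to $L$ is therefore surjective in degree $m+1$. By the norm residue theorem \cite{Voevodsky}, the cokernel of the norm $K^M_{m+1}(L')\to K^M_{m+1}(L)$ is divisible. It is also killed by $[L':L]$, so it vanishes. Thus the image of $K^M_{m+1}(L)$ consists of norms from $L'\ls{t}$ as well.
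\end{proof}

\end{document}
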